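\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\jap}[1]{\langle#1\rangle}
\newcommand{\D}{\mathbf D}
\newcommand{\J}{\mathbf J}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\ud}{\mathrm d}
\newcommand{\pp}{\mathrm{pp}}
\newcommand{\ext}{\mathrm{ext}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\slim}{s-lim}

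\begin{document}

\title{Asymptotic completeness for many-anyon systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove asymptotic completeness for any number of anyons in the plane interacting through short range pair potentials. The masses and the statistics are arbitrary, and the statistics may be non-abelian. The statistical gauge potential decays only like $r^{-1}$, couples to the velocities, and is singular at collisions. Following the strategy of Oh and Pusateri for the Chern--Simons--Schr\"odinger system, we carry out the propagation estimates covariantly, so that they involve only the curvature, and we choose a gauge afterwards. For abelian anyons, point-like or extended, we find that the unmodified channel wave operators exist and are complete in the Coulomb gauge.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long time behavior of $N$ interacting \emph{anyons}. In the simplest case, that of point-like abelian anyons, the Hamiltonian is
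\begin{equation}\label{eq:A}\tag{A}
\sum_{j=1}^N\frac1{2m_j}\Big(-i\nabla_j+\sum_{k\ne j}\alpha_{jk}\frac{(x_j-x_k)^\perp}{|x_j-x_k|^2}\Big)^2+\sum_{j<k}V_{jk}(x_j-x_k),\qquad x_j\in\R^2 .
\end{equation}
Here $m_j>0$ are the masses, $\alpha_{jk}=\alpha_{kj}\in\R$ are the statistics parameters, and $V_{jk}$ are short range potentials. Our main theorem says that every state is asymptotically a superposition of bound clusters in free motion. It covers \eqref{eq:A}, extended anyons, and anyons with an arbitrary finite dimensional unitary representation of the braid group; see Theorems \ref{thm:main} and \ref{thm:Coulomb}.

Anyons go back to Leinaas--Myrheim \cite{LM}, Goldin--Menikoff--Sharp \cite{GMS} and Wilczek \cite{W}, and they describe the quasiparticles of the fractional quantum Hall effect. Mathematical work on many anyons has concentrated on energy inequalities \cite{LS,LQ} and on the almost-bosonic limit $N\to\infty$, both static \cite{LR,ALG} and dynamic \cite{GL,GP}. That limit leads to the Chern--Simons--Schr\"odinger system, for which Oh and Pusateri \cite{OP} proved small data scattering.

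For ordinary particles, asymptotic completeness is due to Sigal--Soffer \cite{SS} for short range potentials, with later proofs by Graf \cite{G} and Yafaev \cite{Y}, and to Derezi\'nski \cite{D} for long range potentials; see also \cite{DG,Gr}. For $N=2$, \eqref{eq:A} reduces to the Aharonov--Bohm problem. Scattering of one particle by a fixed magnetic field is well understood, for a point flux \cite{Ru}, for long range vector potentials \cite{LT,RY}, and for several fixed fluxes \cite{CF}. We are not aware of a published completeness theorem for $N\ge3$ interacting anyons.

The obstacle is the statistical interaction. Expanding the squares in \eqref{eq:A} produces velocity dependent pair terms of size $r^{-1}$, three-body terms, and the singularities $\alpha_{jk}^2r^{-2}$, which are not locally integrable. The $N$-body theorems just quoted do not apply to such an operator. Moreover, when two clusters separate, each exerts on the \emph{internal} motion of the other a vector potential of size $t^{-1}$, which is not integrable in time.

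We get around this by the two steps used in \cite{OP}.
\begin{list}{}{\leftmargin=2em}
\item[1)] Commutators with covariant derivatives, and with the covariant Galilean operator $\J=x+2it\D$, involve the connection only through its curvature. The curvature is of short range, and for point-like anyons it vanishes off the collision set. Thus all propagation estimates can be proved without choosing a gauge.
\item[2)] Only then do we choose a gauge. Near each asymptotic direction, the long range interaction between clusters can be gauged away. In the abelian case we return to the Coulomb gauge. There the potential annihilates the radial vector field, and this null structure shows that no phase correction is needed.
\end{list}

Our argument combines this strategy with the time dependent $N$-body method. The convex weights are Graf's \cite{G}, the use of the asymptotic velocity follows Derezi\'nski \cite{D,DG}, the comparison of dynamics goes back to Deift--Simon \cite{DS}, and the positive commutator estimate to \cite{M,PSS,FH}. We prove the versions that we need, since the existing ones do not cover our operators.

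\subsection{Statement of the main theorem}\label{sec:statement}
We remove the center of mass and work on
\[
X=\Big\{x\in(\R^2)^N:\sum m_jx_j=0\Big\},\qquad |x|^2=\sum 2m_j|x_j|^2 .
\]
For a partition $a$ of $\{1,\dots,N\}$ into clusters, let $X_a$ be the subspace on which $x_j=x_k$ whenever $j,k$ lie in the same cluster. Let $X^a$ be its orthogonal complement, and write $x=x_a+x^a$. We write $a'\le a$ if $a'$ is finer than $a$. The letter $b$ always denotes a pair $\{j,k\}$, identified with the partition whose only nontrivial cluster is that pair. Then $x^b\in X^b\cong\R^2$ is a multiple of $x_j-x_k$, and we denote its polar coordinates by $(r_b,\theta_b)$. Put
\[
\Omega=\{x:x^b\ne0\ \forall b\},\qquad \Omega^a=\{z\in X^a:z^b\neq0\ \forall b\le a\},\qquad Z_a=\{y\in X_a:y^b\ne0\ \forall b\not\le a\}.
\]
The sets $Z_a$ partition $X$.

\begin{definition}[Anyon system]\label{def:system}
An \emph{anyon system} consists of a Hermitian vector bundle $E\to\Omega$ of finite rank with a flat unitary connection $\nabla^E$, and, for each pair $b$, a real locally Lipschitz function $\kappa_b$ on $(0,\infty)$ and a real measurable function $V_b$ on $X^b$. We assume that, for some $0<\mu\le1$,
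\begin{equation}\label{eq:hyp}
|\kappa_b(r)|\lesssim\jap r^{-\mu},\qquad|\kappa_b'(r)|\lesssim r\jap r^{-2-\mu},\qquad|V_b(z)|\lesssim|z|^{-1}\jap z^{-\mu}.
\end{equation}
Let $A=\sum_b\kappa_b(r_b)\,\ud\theta_b$, $\D=\nabla^E+iA$ and $V=\sum_bV_b(x^b)$. The Hamiltonian $H$ on $\HH=L^2(\Omega,E)$ is defined by the closure of the form
\[
q(\psi)=\nrm{\D\psi}^2+\ip\psi{V\psi},\qquad\psi\in C_c^\infty(\Omega,E).
\]
\end{definition}

Flat bundles over $\Omega$ correspond to unitary representations of the pure braid group $\pi_1(\Omega)$. We call the system \emph{abelian} if $E=\Omega\times\mathbb C$ and $\nabla^E=\nabla+i\sum_b\alpha_b\ud\theta_b$ with $\alpha_b\in\R$. Then $\kappa_b=0$ gives the Friedrichs realization of \eqref{eq:A}, and $\kappa_b(r)=\alpha_b\min(r^2/r_0^2-1,0)$ gives the extended anyons of radius $r_0$ studied in \cite{LR}.

We next describe the free motion of bound clusters. Let
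\[
\NN_a=\Big\{x:\ x_a\in Z_a,\ \ |x^a|<\tfrac12|(x_a)^b|\ \ \forall b\not\le a\Big\}.
\]
Then $\NN_a\cap\Omega=\NN_a\cap(Z_a\times\Omega^a)$. Rescaling $x^a$ shows that the inclusion of this set in $Z_a\times\Omega^a$ is a homotopy equivalence. Hence $E|_{\NN_a\cap\Omega}$ extends uniquely to a flat bundle $E_a$ over $Z_a\times\Omega^a$. Let $\HH_a=L^2(Z_a\times\Omega^a,E_a)$, and regard multiplication by $1_{\NN_a}$ as a map $\HH_a\to\HH$.

On each slice $\{y\}\times\Omega^a$, Definition \ref{def:system} with the pairs $b\le a$ gives the internal Hamiltonian $H^a$. We let $H^a$ act slice by slice on $\HH_a$, and we write $\Pi_a$ for the slice-wise projection onto its pure point subspace. For the finest partition, $H^a=0$ and $\Pi_a=1$. With $d_a=\dim X_a$, set
\begin{equation}\label{eq:Ua}
(U_a(t)f)(x)=t^{-d_a/2}e^{i|x_a|^2/4t}\,(e^{-itH^a}f)(x_a/t,x^a),\qquad t>0 .
\end{equation}
The fibers over $(x_a/t,x^a)$ and $(x_a,x^a)$ are identified by parallel transport along the segment joining them.

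\begin{theorem}[Main Theorem]\label{thm:main}
For every anyon system, every partition $a$ and every $f\in\Pi_a\HH_a$, the limit
\[
W_af=\lim_{t\to+\infty}e^{itH}1_{\NN_a}U_a(t)f
\]
exists in $\HH$. The operator $\bigoplus_aW_a:\bigoplus_a\Pi_a\HH_a\to\HH$ is unitary, and
\[
HW_a=W_a\big(H^a+\tfrac14|x_a|^2\big).
\]
In particular, $H$ has no singular continuous spectrum.
\end{theorem}

For an abelian system, let $H_a=H^a-\Delta_{X_a}$ be the operator on $L^2(X)$ obtained by deleting $\alpha_b,\kappa_b,V_b$ for all $b\not\le a$.

\begin{theorem}[Unmodified scattering in the Coulomb gauge]\label{thm:Coulomb}
For every abelian anyon system, the wave operators
\[
\slim_{t\to+\infty}e^{itH}e^{-itH_a}\big(1\otimes1_\pp(H^a)\big)
\]
exist. Their ranges are mutually orthogonal and span $L^2(X)$.
\end{theorem}

Complex conjugation gives the corresponding statements as $t\to-\infty$. For identical anyons, permutations act on $E$ and commute with $H$. All our constructions are equivariant, so both theorems restrict to the invariant sections. The hypothesis \eqref{eq:hyp} allows screened Coulomb potentials. We do not treat unscreened Coulomb tails, or self-adjoint extensions other than the Friedrichs one.

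\subsection{Notations and conventions}
\begin{list}{\labelitemi}{\leftmargin=1.5em}
\item Inner products are antilinear in the first variable, and repeated indices are summed. We write $\psi_t=e^{-itH}\psi$, and $Y^b$ for the component of a vector field $Y$ along $X^b$.
\item $Q$ is the form domain, with $\nrm\psi_Q^2=\nrm{\D\psi}^2+\nrm\psi^2$, and $Q^*$ is its dual. By the diamagnetic inequality $|\nabla|\psi||\le|\D\psi|$, each $|V_b|$ is form bounded with relative bound zero. Hence $\nrm{\psi_t}_Q\lesssim\nrm\psi_Q$.
\item The embedding $Q\to L^2(|x|\le L)$ is compact. This is Rellich's theorem away from the collision set, and the bound on $\nrm{|\psi|}_{H^1(X)}$ excludes concentration near it.
\item Bounded Lipschitz functions preserve $Q$. Bounded smooth functions with bounded derivatives preserve $\Dom H$.
\item The curvature is given by $[\D_k,\D_l]=iF_{kl}$. Here $F=\ud A=\sum_bF^b$, where $F^b$ is a $2$-form on $X^b$ with $|F^b|\lesssim\jap{r_b}^{-2-\mu}$.
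\item Results about $H$ apply with the same proofs to each $H^a$, with $X$ replaced by $X^a$ and with only the partitions finer than $a$.
\end{list}

\section{Main ideas}

\subsubsection*{Covariant propagation estimates}
For a smooth function $g$, the second time derivative of $\ip{\psi_t}{tg(x/t)\psi_t}$ equals
\[
t^{-3}\ip{\J\psi_t}{g''(x/t)\J\psi_t}
\]
plus error terms, and the connection enters the errors only through $F$. If $g$ is independent of $x^b$ near each collision plane $X_b$, the errors are integrable in time. Convex weights then control the main term, and we deduce that $x/t$ has a limit, the \emph{asymptotic velocity}.

\subsubsection*{Transition to the cluster dynamics}
On a narrow cone around a point of $Z_a$, the flat bundle $E$ is pulled back from $\Omega^a$. In the corresponding gauge, $H$ differs from a cluster Hamiltonian by short range terms. The covariant estimates hold for both operators, so the two dynamics can be compared.

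\subsubsection*{States with zero asymptotic velocity}
A state whose velocity lies in $Z_a$ has internal velocity zero. A Mourre estimate shows that such an internal state is bound. The conjugate operator is the covariant generator of dilations, so again only $F$ appears.

\subsubsection*{The null structure in the Coulomb gauge}
In the abelian case the local gauge transformations are exponentials of $\sum\alpha_b\theta_b$. Since $x\cdot\nabla\theta_b=0$, they are constant along rays. They therefore change the scattering data by a fixed phase, rather than by a phase growing like $\log t$.

\subsection*{Structure of the paper}
Section \ref{sec:red} derives both theorems from three propositions, which correspond to the first three ideas above. These are proved in Sections \ref{sec:prop}, \ref{sec:trans} and \ref{sec:zero}.

\section{Reduction of the main theorem}\label{sec:red}

We first fix the local gauges. Let $y_0\in Z_a\setminus\{0\}$, and let $\Gamma$ be the open cone generated by a small ball centered at $y_0$. If the ball is small enough, then
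\begin{itemize}
\item $\Gamma\subset\NN_a$, and $|x^b|\gtrsim|x|$ on $\Gamma$ for all $b\not\le a$;
\item the projection of $\Gamma$ to $X_a$ is the convex cone $\Gamma_a=\Gamma\cap X_a\subset Z_a$.
\end{itemize}
We call $\Gamma$ a \emph{chart of type $a$}. Since $\Gamma_a$ is convex, parallel transport identifies $E_a$ over $\Gamma_a\times\Omega^a$ with the pull-back of a flat bundle $E^a\to\Omega^a$. The \emph{local model} is the operator
\[
H_a=H^a-\Delta_{X_a}\quad\text{on }L^2(X_a)\otimes L^2(\Omega^a,E^a).
\]
We denote its covariant derivative by $\D^{(a)}$. Sections supported in $\Gamma$ belong to both Hilbert spaces. Let $A^\ext$ and $V^\ext$ be the parts of $A$ and $V$ coming from the pairs $b\not\le a$. Since $\dv A^\ext=0$, on $\Gamma\cap\{|x|\ge1\}$ we have
\begin{equation}\label{eq:local}
\begin{gathered}
\D=\D^{(a)}+iA^\ext,\qquad H=H_a-2iA^\ext\cdot\D^{(a)}+|A^\ext|^2+V^\ext,\\
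|A^\ext|+|V^\ext|\lesssim|x|^{-1-\mu}.
\end{gathered}
\end{equation}
In particular, a smooth cutoff supported in this region, in a closed subcone of $\Gamma$, and with bounded derivatives, maps the form domain and operator domain of either operator into those of the other.

\begin{proposition}[Asymptotic velocity]\label{prop:velocity}
There is a projection valued measure $P$ on $X$, commuting with $H$ and with $P(X)=1$, such that for every bounded continuous function $g$,
\[
\slim_{t\to+\infty}e^{itH}g(x/t)e^{-itH}=P(g):=\int g\,\ud P .
\]
\end{proposition}

\begin{proposition}[Transition to the cluster dynamics]\label{prop:trans}
Let $\Gamma$ be a chart with local model $H_a$, and let $g\in C_c(\Gamma)$. Then the following limits exist:
\[
\slim_{t\to+\infty}e^{itH_a}g(x/t)e^{-itH},\qquad\slim_{t\to+\infty}e^{itH}g(x/t)e^{-itH_a}.
\]
\end{proposition}

\begin{proposition}[States with zero velocity are bound]\label{prop:zero}
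We have $P(\{0\})=1_\pp(H)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $\HH=\bigoplus_aP(Z_a)\HH$, it suffices to show that $W_a$ exists, intertwines as stated, and maps $\Pi_a\HH_a$ isometrically onto $P(Z_a)\HH$. For the partition with one cluster, $Z_a=\{0\}$ and $U_a(t)=e^{-itH}$, so this is Proposition \ref{prop:zero}. Let $a$ be any other partition.

Fix a chart $\Gamma$ of type $a$, a compact set $K\subset\Gamma_a$, and $g\in C_c(\Gamma)$ equal to $1$ near $K$. Let $\FF$ be the unitary partial Fourier transform
\[
\FF\varphi(y)=(4\pi i)^{-d_a/2}\int_{X_a}e^{-iy\cdot x_a/2}\varphi(x_a)\,\ud x_a .
\]
The asymptotic formula for the free Schr\"odinger group gives, in the local model,
\begin{equation}\label{eq:free}
e^{-itH_a}\varphi=U_a(t)\FF\varphi+o(1)\quad\text{in }L^2 .
\end{equation}

\emph{Existence.} Let $f\in\Pi_a\HH_a$ vanish for $x_a\notin K$, and put $\varphi=\FF^{-1}f$. The orbit of $f$ under $e^{-itH^a}$ is precompact. Hence, for every bounded function $h$ that is continuous near $K$,
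\begin{equation}\label{eq:bound}
\big(h(x/t)-h(x_a/t)\big)U_a(t)f\to0 .
\end{equation}
It follows that $1_{\NN_a}U_a(t)f=g(x/t)e^{-itH_a}\varphi+o(1)$, and that the norm of this vector tends to $\nrm f$. By Proposition \ref{prop:trans}, $W_af$ exists. Since $g(x/(t+s))-g(x/t)\to0$ uniformly, $W_a\FF$ intertwines $H_a$ with $H$. Moreover, $\FF H_a\FF^{-1}=H^a+|x_a|^2/4$. Finally, \eqref{eq:bound} gives $P(h)W_af=W_a(h|_{X_a}f)$ for bounded continuous $h$, so $W_af\in P(K)\HH$.

Finite sums of such $f$, over all charts and with disjoint sets $K$, are dense in $\Pi_a\HH_a$. Their images are orthogonal. Since $1_{\NN_a}U_a(t)$ is a contraction, $W_a$ exists on $\Pi_a\HH_a$ and is an isometry into $P(Z_a)\HH$ with the stated intertwining property.

\emph{Completeness.} Let $\psi\in P(K)\HH$, and put $\varphi=\lim e^{itH_a}g(x/t)\psi_t$. For each bounded continuous $h$ that vanishes on $K$,
\begin{equation}\label{eq:vanish}
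\nrm{h(x/t)e^{-itH_a}\varphi}=\nrm{(hg)(x/t)\psi_t}+o(1)\to0 .
\end{equation}
First take $h=\min(1,|x^a|)$, which commutes with $\Delta_{X_a}$. Proposition \ref{prop:velocity} for $H^a$ shows that $\varphi\in\Ran(1\otimes P^a(\{0\}))$, where $P^a$ is the asymptotic velocity of $H^a$. By Proposition \ref{prop:zero} for $H^a$, we get $\varphi\in\Ran(1\otimes1_\pp(H^a))$.

Next take $h=\min(1,\operatorname{dist}(x_a,K))$. Then \eqref{eq:free} and \eqref{eq:vanish} show that $f=\FF\varphi$ vanishes for $x_a\notin K$. Thus $f\in\Pi_a\HH_a$, and
\[
\psi_t=g(x/t)^2\psi_t+o(1)=g(x/t)e^{-itH_a}\varphi+o(1)=1_{\NN_a}U_a(t)f+o(1).
\]
So $\psi=W_af$. The spaces $P(K)\HH$ span a dense subspace of $P(Z_a)\HH$, and $\Ran W_a$ is closed. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Coulomb}]
We may realize $E_a$ as the trivial line bundle over $Z_a\times\Omega^a$ with connection
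\[
\nabla+i\sum_{b\le a}\alpha_b\,\ud[\theta_b(x^a)]+i\sum_{b\not\le a}\alpha_b\,\ud[\theta_b(x_a)] .
\]
The identification of $E_a$ with $E$ over $\NN_a\cap\Omega$ is then multiplication by $e^{-i\omega}$, where
\[
\omega(x)=\sum_{b\not\le a}\alpha_b\big(\theta_b(x)-\theta_b(x_a)\big).
\]
We take the branch that vanishes at $x^a=0$. It is single valued on $\NN_a$ because $|x^b-(x_a)^b|<|(x_a)^b|$ there.

Each $\theta_b$ is homogeneous of degree zero, so the parallel transport in \eqref{eq:Ua} is the identity. Hence \eqref{eq:free} holds globally, for the operator $H_a$ of Theorem \ref{thm:Coulomb}. Also, $h=1_{\NN_a}e^{-i\omega}$ is homogeneous of degree zero, continuous near $Z_a$, and equal to $1$ on $Z_a$. By \eqref{eq:bound} and density, $(h-1)U_a(t)f\to0$ for all $f\in\Pi_a\HH_a$. The wave operator in Theorem \ref{thm:Coulomb} therefore exists and equals $W_a\Pi_a\FF$. Now apply Theorem \ref{thm:main}.
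\end{proof}

\section{Covariant propagation estimates}\label{sec:prop}

In this section we prove Proposition \ref{prop:velocity}. Lemmas \ref{lem:comm} and \ref{lem:prop} hold with the same proofs for every local model $H_a$, since passing to $H_a$ only removes some of the pairs.

\subsection{Commutation formula}
Let $Y$ be a smooth real vector field on $X$ whose derivatives of order at least one are bounded. We call $Y$ \emph{admissible} if there is $\delta>0$ such that, for every $b$, $Y^b(x)$ is a real multiple of $x^b$ whenever $|x^b|<\delta$. In that case $|Y^b|\lesssim|x^b|$, and the flow of $Y$ preserves $\Omega$. Put $T_Y=Y\cdot\D+\frac12\dv Y$, and define
\begin{equation}\label{eq:cY}
\begin{aligned}
c_Y(\psi)={}&2\Re\ip{\D_k\psi}{(\partial_kY_l)\D_l\psi}+\Re\ip{\D_k\psi}{(\partial_k\dv Y)\psi}\\
&+\sum_b2\Re\ip{\D_k\psi}{iF^b_{kl}Y^b_l\psi}+\sum_b\int V_b\,\dv(Y^b|\psi|^2)\,\ud x .
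\end{aligned}
\end{equation}
By \eqref{eq:hyp}, $|F^b||Y^b|$ and $|V_b||Y^b|$ are bounded, so $c_Y$ is a bounded quadratic form on $Q$. We use the same symbol for its polarization.

\begin{lemma}\label{lem:comm}
If $Y$ is admissible and bounded, then
\begin{equation}\label{eq:comm}
\ip{H\varphi}{T_Y\psi}+\ip{T_Y\varphi}{H\psi}=c_Y(\varphi,\psi)\qquad(\varphi,\psi\in\Dom H).
\end{equation}
If $Y=x$, then $c_Y(\psi)=0$ for every eigenfunction $\psi$ of $H$.
\end{lemma}

\begin{proof}
For $\psi\in C_c^\infty(\Omega,E)$ we have
\[
\D_kT_Y\psi=T_Y\D_k\psi+(\partial_kY_l)\D_l\psi+\tfrac12(\partial_k\dv Y)\psi+iF_{kl}Y_l\psi .
\]
We also have $2\Re\ip\psi{V_bT_Y\psi}=\int V_b\dv(Y|\psi|^2)$. Here $Y$ may be replaced by $Y^b$, since $V_b$ depends only on $x^b$. As $T_Y$ is antisymmetric, we obtain $2\Re q(\psi,T_Y\psi)=c_Y(\psi)$.

The space $C_c^\infty(\Omega,E)$ need not be an operator core, so we pass to $\Dom H$ by means of the flow. Write
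\[
T_Y=T^0+im,\qquad T^0=Y\cdot\nabla^E+\tfrac12\dv Y,\qquad m=Y\cdot A .
\]
The $b$-th term of $m$ vanishes for $|x^b|<\delta$, so $m$ is bounded and Lipschitz. Thus
\[
c^1(\varphi,\psi)=q(\varphi,im\psi)+q(im\varphi,\psi)
\]
is bounded on $Q$, and so is $c^0=c_Y-c^1$.

The unitary group $e^{sT^0}$ acts by parallel transport along the flow of $Y$, with the Jacobian factor. It preserves $C_c^\infty(\Omega,E)$, and on that space $\frac{\ud}{\ud s}q(e^{sT^0}\psi)=c^0(e^{sT^0}\psi)$. By Gronwall's inequality and density, $e^{sT^0}$ is a strongly continuous group on $Q$, and the integrated identity holds on $Q$. For $\varphi,\psi\in\Dom H$ this gives
\begin{equation}\label{eq:flow}
\ip{H\varphi}{e^{sT^0}\psi}-\ip{e^{-sT^0}\varphi}{H\psi}=\int_0^sc^0\big(e^{(\sigma-s)T^0}\varphi,e^{\sigma T^0}\psi\big)\,\ud\sigma .
\end{equation}
If $Y$ is bounded, then $Q$ lies in the domain of the generator $T^0$. Dividing by $s$, letting $s\to0$ and adding $c^1$ yields \eqref{eq:comm}. If $Y=x$, then $m=0$, and the left side of \eqref{eq:flow} vanishes when $\varphi=\psi$ is an eigenfunction. The same limit gives $c_Y(\psi)=0$.
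\end{proof}

\subsection{Convex weights}
A smooth real function $g$ on $X$ is \emph{adapted} if there is $\delta>0$ such that $(\nabla g)^b(y)=0$ whenever $|y^b|<\delta$, for every $b$. Let $\GG$ be the algebra of adapted functions with compact support. The next lemma is a version of Graf's construction \cite{G,DG}.

\begin{lemma}\label{lem:weights}
\textup{(i)} $\GG$ is uniformly dense in the real functions in $C_0(X)$. Every real function in $C_c(O)$, with $O$ open, is a uniform limit of elements of $\GG$ supported in $O$.

\textup{(ii)} For each $g\in\GG$ there is an adapted convex function $R$ with $-R''\le g''\le R''$. It may be chosen so that $\nabla R$ and $R-y\cdot\nabla R$ are bounded with all their derivatives, and $y\cdot R''y$ is bounded.
\end{lemma}

\begin{proof}
Let $\varepsilon>0$ be small, and put $e_a=\varepsilon^{\#a}$, where $\#a$ is the number of clusters. Let $a(y)$ maximize $|y_a|^2+e_a$, with ties broken by a fixed ordering. Comparison with the finest partition shows that each maximizer $a$ satisfies $|y^a|^2\le e_a$.

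We claim that if $|y^b|^2\le\varepsilon^N$, then each maximizer $a$ satisfies $a\ge b$. Otherwise, let $a'$ be obtained from $a$ by merging the two clusters that meet $b$. Then $X^{a'}=X^a+X^b$, so $|y^{a'}|^2\le Ce_a$, whereas $e_{a'}=e_a/\varepsilon$. For small $\varepsilon$ this gives $|y_{a'}|^2+e_{a'}>|y|^2+e_a$, a contradiction.

Consequently, $a(y)$ and $y_{a(y)}$ depend only on $y_b$ in the region $|y^b|^2\le\varepsilon^N$. Any locally bounded measurable function of these two quantities thus becomes adapted after mollification at a small enough scale.

For (i), let $f\in C_c^\infty(X)$. The function $f(y_{a(y)})$ is within $O(\sqrt\varepsilon)$ of $f$, and mollifying it proves density. Composing an approximation of a continuous bump function with a smooth step function gives an element of $\GG$ supported in $O$ and equal to $1$ on a given compact subset. Multiplying by it proves the second assertion.

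For (ii), consider
\[
R_0(y)=\max_a\,(|y_a|^2+e_a)^{1/2},\qquad R_1=\nu*R_0,
\]
where $\nu\ge0$ is a mollifier with small support. Then $R_1$ is adapted and convex, and $\nabla R_1$ is bounded with all its derivatives.

Let $\mathsf e=y\cdot\nabla$. Almost everywhere, $h:=R_0-\mathsf eR_0=e_{a(y)}/R_0=O(\jap y^{-1})$. We have $\mathsf e(\nu*u)=\nu*\mathsf eu+\nu_1*u$ with $\nu_1=\dv(y\nu)$. Setting $\nu_2=\dv(y\nu_1)$, we find
\[
R_1-\mathsf eR_1=\nu*h-\nu_1*R_0,\qquad y\cdot R_1''y=-\mathsf e(\nu*h)+\nu_1*(R_0-h)+\nu_2*R_0 .
\]
Since $\nu_1,\nu_2$ have mean zero and $R_0$ is Lipschitz, these expressions satisfy the required bounds.

Now let $y_0\in Z_a$, and let $\pi_a$ be the projection onto $X_a$. For small $\varepsilon$ and $y$ near $y_0$, the bound $|y^{a(y)}|^2\le\varepsilon$ forces $a(y)\le a$, and the claim forces $a(y)\ge a$. So $R_0=(|y_a|^2+e_a)^{1/2}$ near $y_0$, and $R_1''\gtrsim\pi_a$ near $y_0$ if $\supp\nu$ is small. On the other hand, $g''=\pi_ag''\pi_a$ near $y_0$, because $g$ is adapted. By compactness of $\supp g$, a large multiple of a finite sum of functions $R_1$ has all the required properties.
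\end{proof}

\subsection{The propagation estimate}
Let $g$ be either an element of $\GG$ or a function $R$ from Lemma \ref{lem:weights}(ii). For $t\ge1$ put
\[
S=t\,g(x/t),\qquad M_g(t)=\partial_tS-2iT_{\nabla S},\qquad\J=x+2it\D .
\]
With $y=x/t$, we have $\partial_tS=g-y\cdot\nabla g$ and $\nabla S=\nabla g$. So $M_g(t)$ is symmetric, and bounded from $Q$ to $L^2$ uniformly in $t$. For $g\in\GG$ it is the Heisenberg derivative of $S$:
\begin{equation}\label{eq:first}
\frac{\ud}{\ud t}\ip{\varphi_t}{S\psi_t}=\ip{\varphi_t}{M_g(t)\psi_t}.
\end{equation}

\begin{lemma}\label{lem:prop}
For $\varphi,\psi\in\Dom H$,
\begin{equation}\label{eq:second}
\frac{\ud}{\ud t}\ip{\varphi_t}{M_g(t)\psi_t}=t^{-3}\ip{\J\varphi_t}{g''(x/t)\J\psi_t}+O(t^{-1-\mu})\nrm\varphi_Q\nrm\psi_Q .
\end{equation}
Consequently, for every $R$ as in Lemma \ref{lem:weights}\textup{(ii)},
\begin{equation}\label{eq:smooth}
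\int_1^\infty\nrm{R''(x/t)^{1/2}\J\psi_t}^2\,\frac{\ud t}{t^3}\lesssim\nrm\psi_Q^2 .
\end{equation}
\end{lemma}

\begin{proof}
By polarization we may take $\varphi=\psi$. The field $Y=\nabla S$ is admissible and bounded. By Lemma \ref{lem:comm}, the derivative in \eqref{eq:second} equals
\[
\ip{\psi_t}{(\partial_t^2S)\psi_t}+4\Re\ip{\psi_t}{-i\nabla\partial_tS\cdot\D\psi_t}+2c_Y(\psi_t).
\]
We have
\[
\partial_t^2S=t^{-1}y\cdot g''y,\qquad\nabla\partial_tS=-t^{-1}g''y,\qquad\partial_kY_l=t^{-1}g''_{kl},
\]
and all of these are bounded. The first two terms, together with the contribution of the first term of \eqref{eq:cY}, add up to $t^{-3}\ip{\J\psi_t}{g''\J\psi_t}$.

It remains to estimate the other terms of \eqref{eq:cY}. We have $\nabla\dv Y=O(t^{-2})$. Moreover, $Y^b$ and $\dv Y^b$ are bounded and vanish for $|x^b|<\delta t$, while $|F^b|+|V_b|\lesssim t^{-1-\mu}$ for $|x^b|\ge\delta t$. This proves \eqref{eq:second}. For $g=R$ the main term is nonnegative, and integration in time gives \eqref{eq:smooth}.
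\end{proof}

\subsection{Proof of Proposition \ref{prop:velocity}}\label{sec:pfvel}
Let $g\in\GG$ and $\psi\in\Dom H$, and choose $R$ by Lemma \ref{lem:weights}(ii). Since $-R''\le g''\le R''$,
\[
|\ip{\J\varphi_t}{g''\J\psi_t}|\le\nrm{(R'')^{1/2}\J\varphi_t}\,\nrm{(R'')^{1/2}\J\psi_t}.
\]
We integrate \eqref{eq:second} and apply \eqref{eq:smooth} to $\varphi$. For $t\ge s$, the vector $v(t)=e^{itH}M_g(t)\psi_t$ then satisfies
\[
\nrm{v(t)-v(s)}_{Q^*}\lesssim\Big(\int_s^\infty\nrm{R''(x/\tau)^{1/2}\J\psi_\tau}^2\frac{\ud\tau}{\tau^3}\Big)^{1/2}+s^{-\mu}\nrm\psi_Q .
\]
By \eqref{eq:smooth} for $\psi$, $v(t)$ converges in $Q^*$.

Let $u(t)=e^{itH}g(x/t)\psi_t$. By \eqref{eq:first}, $(tu)'=v$, so $u(t)$ also converges in $Q^*$. It is bounded in $Q$, and $\nrm w^2\le\nrm w_Q\nrm w_{Q^*}$. Hence $u(t)$ converges in $L^2$.

By density, the strong limit in the proposition exists for all $g\in C_0(X)$. It defines a $*$-homomorphism, and hence a projection valued measure $P$. This measure commutes with $e^{isH}$, because $g(x/(t+s))-g(x/t)\to0$ uniformly.

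Finally, let $\psi\in C_c^\infty(\Omega,E)$ and $w=\min(\jap x,n)$. Then
\[
\Big|\frac{\ud}{\ud t}\nrm{w\psi_t}^2\Big|\le4\nrm{w\psi_t}\nrm{\D\psi_t}.
\]
Letting $n\to\infty$ gives $\nrm{\jap x\psi_t}\le C_\psi t$ for $t\ge1$. The distribution of $x/t$ is therefore tight. This proves $P(X)=1$ and extends the convergence to all bounded continuous $g$. \qed

\section{From the full dynamics to the cluster dynamics}\label{sec:trans}

\begin{proof}[Proof of Proposition \ref{prop:trans}]
By Lemma \ref{lem:weights}(i) we may assume that $g\in\GG$ and $\supp g\subset\Gamma$. Let $(H',H'')$ be either $(H_a,H)$ or $(H,H_a)$, and use primes accordingly on $Q$, $\D$ and $\J$. For $\varphi\in\Dom H'$ and $\psi\in\Dom H''$, put
\[
\varphi_t=e^{-itH'}\varphi,\qquad\psi_t=e^{-itH''}\psi .
\]
We define $M_g(t)$ using $\D''$.

Choose $\eta\in C_c^\infty(\Gamma)$ equal to $1$ near $\supp g$. For large $t$, the section $\tilde\varphi_t=\eta(x/t)\varphi_t$ belongs to $\Dom H''$, and $\nrm{\tilde\varphi_t}_{Q''}\lesssim\nrm\varphi_{Q'}$. By \eqref{eq:local}, on the support of $g(x/t)$ we have
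\[
|H''\tilde\varphi_t-H'\varphi_t|+|\D''\tilde\varphi_t-\D'\varphi_t|\lesssim t^{-1-\mu}\big(|\D'\varphi_t|+|\varphi_t|\big).
\]
The computations behind \eqref{eq:first} and \eqref{eq:second} are identities between forms on the operator domain at a fixed time. We apply them for $H''$ to the pair $(\tilde\varphi_t,\psi_t)$. Since $\nrm S_{L^\infty}\lesssim t$, we obtain
\begin{align*}
\frac{\ud}{\ud t}\ip{\varphi_t}{S\psi_t}&=\ip{\varphi_t}{M_g(t)\psi_t}+O(t^{-\mu})\nrm\varphi_{Q'}\nrm\psi_{Q''},\\
\frac{\ud}{\ud t}\ip{\varphi_t}{M_g(t)\psi_t}&=t^{-3}\ip{\J'\varphi_t}{g''(x/t)\J''\psi_t}+O(t^{-1-\mu})\nrm\varphi_{Q'}\nrm\psi_{Q''}.
\end{align*}
Here $g''$ still denotes the Hessian.

The estimate \eqref{eq:smooth} holds for both $H'$ and $H''$, with the same weight $R$. As in \S\ref{sec:pfvel}, the second identity shows that $v(t)=e^{itH'}M_g(t)\psi_t$ converges in $(Q')^*$. By the first identity, $u(t)=e^{itH'}g(x/t)\psi_t$ satisfies $(tu)'=v+O(t^{-\mu})$ in $(Q')^*$. So $u(t)$ converges in $(Q')^*$. It is bounded in $Q'$, and hence converges in $L^2$. The result follows by density of $\Dom H''$.
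\end{proof}

\section{States with zero asymptotic velocity}\label{sec:zero}

\subsection{The Mourre estimate}
Let $c$ be the form \eqref{eq:cY} with $Y=x$. For $\lambda\in\R$, let $\rho(\lambda)\in(-\infty,\infty]$ be the supremum of all $\theta$ such that, for some $\delta>0$,
\[
c(\psi)\ge\theta\nrm\psi^2\qquad\text{for all }\psi\in\Ran1_{[\lambda-\delta,\lambda+\delta]}(H).
\]
The function $\rho$ is lower semicontinuous.

Call a bounded sequence $u_n\in\Dom H$ a \emph{$\lambda$-sequence} if $(H-\lambda)u_n\to0$. For such a sequence, $u_n-1_{[\lambda-\delta,\lambda+\delta]}(H)u_n\to0$ in $Q$ for each $\delta>0$. Therefore $\rho(\lambda)$ is also the supremum of all $\theta$ such that
\begin{equation}\label{eq:seq}
\liminf_{n\to\infty}\big(c(u_n)-\theta\nrm{u_n}^2\big)\ge0
\end{equation}
for every $\lambda$-sequence. We define $c^a,\rho^a$ for $H^a$, and $c_a,\rho_a$ for a local model $H_a$, in the same way.

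\begin{lemma}\label{lem:mourre}
We have $\rho\ge0$, and the set $\mathcal T=\{\lambda:\rho(\lambda)=0\}$ is countable.
\end{lemma}

\begin{proof}
We use induction on $\dim X$, within the class of internal Hamiltonians. If $X=\{0\}$, then $H=0$, $c=0$ and $\mathcal T=\{0\}$. Otherwise, cover the unit sphere by finitely many charts $\Gamma_i$, with local models $H_{a_i}$. The lemma holds for each $H^{a_i}$ by the induction hypothesis.

\emph{Step 1: the local models.} We have $c_a(u)=c^a(u)+2\nrm{\nabla_{X_a}u}^2$. A Fourier transform in $x_a$ decomposes $H_a$ into the fibers $H^a+k$, $k\ge0$, and $c_a$ into the forms $c^a+2k$. Only a compact set of values of $k$ contributes to energies near $\lambda$. Covering this set by finitely many intervals, we get
\[
\rho_a(\lambda)\ge\inf_{k\ge0}\big(\rho^a(\lambda-k)+2k\big).
\]
Hence $\rho_a\ge0$. By lower semicontinuity of $\rho^a$, we also have $\rho_a(\lambda)>0$ whenever $\rho^a(\lambda)>0$. So $\rho_*=\min_i\rho_{a_i}$ is nonnegative and vanishes only on a countable set.

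\emph{Step 2: sequences escaping to infinity.} Let $u_n$ be a $\lambda$-sequence tending weakly to zero. We claim that \eqref{eq:seq} holds for all $\theta<\rho_*(\lambda)$.

By local compactness there are $L_n\to\infty$ with $\nrm{u_n}_{L^2(|x|\le2L_n)}\to0$. Take smooth real functions $j_0,j_i$ with $j_0^2+\sum j_i^2=1$, such that $j_0$ is supported in $|x|\le2$, and each $j_i$ is supported in $\Gamma_i\cap\{|x|\ge1\}$ and homogeneous of degree zero for $|x|\ge2$. Put $u_{n,i}=j_i(x/L_n)u_n$. The derivatives of the cutoffs are $O(L_n^{-1})$. Hence each $u_{n,i}$ is a $\lambda$-sequence for $H$, and \eqref{eq:cY} gives
\[
c(u_n)=c(u_{n,0})+\sum_{i\ge1}c(u_{n,i})+o(1).
\]
Since $u_{n,0}\to0$ in $L^2$ and $(H-\lambda)u_{n,0}\to0$, we have $u_{n,0}\to0$ in $Q$.

For $i\ge1$, \eqref{eq:local} shows that $u_{n,i}$ is a $\lambda$-sequence for $H_{a_i}$. Also $c(u_{n,i})=c_{a_i}(u_{n,i})+O(L_n^{-\mu})$, because on its support the pairs $b\not\le a_i$ satisfy
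\[
|\kappa_b\,\ud\theta_b|+r_b|F^b|+(1+r_b)|V_b|\lesssim L_n^{-\mu}.
\]
The claim follows from \eqref{eq:seq} for the operators $H_{a_i}$.

\emph{Step 3: general sequences.} Any subsequence of a $\lambda$-sequence has a further subsequence $u_n$ that converges weakly in $Q$ to some $u$ with $Hu=\lambda u$. By Lemma \ref{lem:comm}, $c(u)=0$. Hence $c(u_n)=c(u_n-u)+o(1)$, and Step 2 applies to $u_n-u$. Since $\rho_*\ge0$, we obtain $\liminf c(u_n)\ge0$, and so $\rho\ge0$.

If $\lambda$ is not an eigenvalue, then $u=0$, and so $\rho(\lambda)\ge\rho_*(\lambda)$. Thus $\mathcal T$ is contained in the union of the point spectrum of $H$ and the set $\{\rho_*=0\}$. Both are countable.
\end{proof}

\subsection{Proof of Proposition \ref{prop:zero}}
Eigenfunctions clearly lie in $\Ran P(\{0\})$. For the converse, let $I$ be a compact interval such that $c\ge\theta>0$ on $\Ran1_I(H)$. We claim that
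\begin{equation}\label{eq:claim}
P(\{0\})1_I(H)=0 .
\end{equation}
Countably many such intervals cover $\R\setminus\mathcal T$. So \eqref{eq:claim} and Lemma \ref{lem:mourre} give $P(\{0\})\le1_{\mathcal T}(H)\le1_\pp(H)$, as required.

To prove \eqref{eq:claim}, let $\psi$ lie in the range of both commuting projections. Take a smooth function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
Y_t=\chi(|x|/t)\,x,\qquad\zeta_t=1-\chi(2|x|/t),\qquad G(t)=\ip{\psi_t}{-iT_{Y_t}\psi_t}.
\]
The field $Y_t$ is admissible and bounded, and its derivatives are bounded uniformly for $t\ge1$.

Since $\psi$ has zero asymptotic velocity, $\zeta_t\psi_t\to0$ in $L^2$. As $H(\zeta_t\psi_t)$ is bounded, we also have $\zeta_t\psi_t\to0$ in $Q$. The fields $Y_t-x$ and $\partial_tY_t$ are supported in $|x|\ge t$, where $\zeta_t=1$, and $\partial_tY_t$ is uniformly bounded. Lemma \ref{lem:comm} therefore gives
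\[
G'(t)=c_{Y_t}(\psi_t)+\ip{\psi_t}{-iT_{\partial_tY_t}\psi_t}=c(\psi_t)+O\big(\nrm{\zeta_t\psi_t}_Q^2\big)\ge\theta\nrm\psi^2-o(1).
\]
Hence $\liminf G(t)/t\ge\theta\nrm\psi^2$.

On the other hand, $|G(t)|\le\nrm{Y_t\psi_t}\nrm{\D\psi_t}$. Applying Proposition \ref{prop:velocity} to $g(y)=|y|\chi(|y|)$, which vanishes at $0$, we get $\nrm{Y_t\psi_t}=o(t)$. So $\psi=0$. This proves \eqref{eq:claim} and completes the proofs of Theorems \ref{thm:main} and \ref{thm:Coulomb}. \qed

\end{document}
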